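\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,stmaryrd,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fs}{\mathfrak{s}}
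\newcommand{\fd}{\mathfrak{d}}
\newcommand{\BG}{\mathrm{B}G}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mst}{\mathrm{M}_{\mathrm{st}}}
\newcommand{\hM}{\widehat{\cM}_{k}}
\newcommand{\tb}{\llbracket t\rrbracket}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Motivic integration over stacks with finite stabilizers]{Motivic integration over stacks with finite stabilizers in equal and mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a motivic measure on the twisted arcs of algebraic stacks with finite diagonal over any complete discrete valuation ring with perfect residue field. The stabilizers may be both wild and non-reduced. We prove the change of variables formula, the crepant invariance of stringy motives, and the motivic McKay correspondence for linear actions of all finite flat group schemes. The wild motivic McKay correspondence was previously known in equal characteristic, for finite groups, for linearly reductive group schemes and for $\alpha_p$. In mixed characteristic, we show that torsors are parametrized by finitely many Deligne-Mumford stacks of finite type, and that the stringy motive of a linear quotient is a finite sum over these stacks.
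\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $O$ be a complete discrete valuation ring with fraction field $K$ and perfect residue field $k$. This paper develops motivic integration over algebraic stacks with finite diagonal over $O$. The ring $O$ may have mixed characteristic, and the stabilizers may be arbitrary finite group schemes.

The motivic McKay correspondence goes back to Batyrev \cite{Bat} and Denef-Loeser \cite{DL}. Yasuda placed it in the framework of Deligne-Mumford (DM) stacks, first in the tame case \cite{Y06} and then in the wild case over $k\tb$ \cite{Y24}. He asked for extensions to mixed characteristic and to more general group schemes, together with suitable spaces of torsors \cite[Problems 8.2, 8.3, 10.1 and 10.2]{YOP}. In mixed characteristic, a point-counting version for finite groups was available \cite{Y17}. For non-reduced group schemes over a field, two cases were known. Satriano and Usatine \cite{SU26} treated linearly reductive group schemes. Posva, Yasuda and R\"osler \cite{PYR} computed the stringy motives of linear $\alpha_p$-quotients by an explicit resolution, proving a conjecture of Tonini and Yasuda \cite{TY}.

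We obtain both extensions at once, for all finite flat group schemes. We also refine the coefficient ring. The ring used in \cite{Y24} has relations such as $\{\AA^n/\Gamma\}=\LL^n$ for finite groups $\Gamma$. Our formulas hold in the complete Grothendieck ring $\hM$ whose only extra relation identifies universally homeomorphic varieties.

\subsection{Twisted arcs}

In \cite{Y24}, a twisted arc is a representable morphism from a stacky formal disk. We retain only its generic point. For an algebraically closed field $F\supset k$, let $K_F$ be the complete unramified extension of $K$ with residue field $F$. A \emph{twisted arc} of a stack $\cX$ is a $K_F$-point of $\cX$ which becomes integral over an algebraic closure of $K_F$. We give the space $\cJ_\infty\cX$ of twisted arcs a measure $\nu_\cX$. For a scheme, this is the usual motivic measure.

\subsection{The change of variables formula}

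Our first result extends \cite[Th.~1.1]{Y24}.

\begin{thm}[Theorem \ref{thm:cov}]\label{thm:A}
Let $\cY$ and $\cX$ be algebraic stacks with finite diagonal, flat and of finite type over $O$, whose generic fibers are generically smooth and of pure dimension. Let $f\colon\cY\to\cX$ be a proper birational morphism with Jacobian order function $\fj_f$. For every measurable function $h$ on $\cJ_\infty\cX$,
\[
\int_{\cJ_\infty\cX}\LL^{h}\,d\nu_\cX=\int_{\cJ_\infty\cY}\LL^{h\circ f-\fj_f}\,d\nu_\cY\quad\text{in }\hM\cup\{\infty\}.
\]
\end{thm}

The shift function of \cite{Y24} does not appear, because it is built into $\nu_\cX$ (Remark \ref{rem:compare}). For quotients of affine schemes by generically \'etale group schemes, we show that $\nu_\cX$ is computed by twisted jets and a shift function, in mixed characteristic as well (Theorem \ref{thm:jets}).

\subsection{Stringy motives}

The measure gives a stringy motive $\Mst(\cX,D)$ to every log pair whose ambient stack is as above. The next result extends \cite[Th.~1.2]{Y24}.

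\begin{thm}[Theorem \ref{thm:crepant}]\label{thm:B}
If $(\cY,E)\to(\cX,D)$ is a crepant proper birational morphism of log pairs over $O$, then $\Mst(\cY,E)=\Mst(\cX,D)$.
\end{thm}

\subsection{The wild McKay correspondence}

Let $G$ be a finite flat group scheme over $O$, and let $\Delta_G$ be the space of $G$-torsors over the fields $K_F$. This is the space of twisted arcs of $\BG$, so it carries the measure $\mu_G:=\nu_{\BG}$, which depends only on $G$. A representation of $G$ defines a function $v$ on $\Delta_G$ by means of tuning modules. The following extends \cite[Th.~1.3]{Y24}.

\begin{thm}[Theorem \ref{thm:McKay}]\label{thm:C}
Let $G$ be any finite flat group scheme over $O$, acting linearly on $\AA^d_O$ and freely outside a closed subset of codimension at least two. Then
\[
\Mst(\AA^d_O/G)=\int_{\Delta_G}\LL^{d-v}\,d\mu_G .
\]
\end{thm}

When $G_K$ is not reduced, torsors can vary in infinite-dimensional families on which $v$ is constant, and $\mu_G$ resembles a Haar measure. When $G_K$ is \'etale, $\mu_G$ is a multiple of the counting measure on a moduli space. Let $\delta$ be the length of the pullback of $\Omega_{G/O}$ by the unit section. It is zero if $G$ is \'etale over $O$.

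\begin{thm}[Theorems \ref{thm:strata} and \ref{thm:jets}]\label{thm:D}
Suppose that $G_K$ is \'etale. Then $\Delta_G$ is the disjoint union of countably many strata, each parametrized by the perfection of a DM stack $[C_i/\Gamma_i]$ of finite type over $k$, and
\[
\mu_G([C_i/\Gamma_i])=\{[C_i/\Gamma_i]\}\,\LL^{-\delta}.
\]
In the situation of Theorem \ref{thm:C}, we can choose the strata so that $v$ takes a constant value $v_i$ on each, and then
\[
\Mst(\AA^d_O/G)=\sum_i\{[C_i/\Gamma_i]\}\,\LL^{d-v_i-\delta}.
\]
If $K$ has characteristic zero, then $G_K$ is always \'etale and finitely many strata suffice.
\end{thm}

We give two applications. The first is the motivic version of Bhargava's mass formula \cite{Bha}, which was proved for power series fields in \cite{Y24,YMass}.

\begin{cor}[Corollary \ref{cor:Bhargava}]
Let $\mathbf{a}$ be the discriminant exponent of \'etale algebras of degree $n$, and let $P(n,m)$ be the number of partitions of $n$ with $m$ parts. For every $O$, including those of mixed characteristic,
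\[
\int_{\Delta_{S_n}}\LL^{-\mathbf{a}}\,d\mu_{S_n}=\sum_{j=0}^{n-1}P(n,n-j)\LL^{-j}.
\]
\end{cor}

The second concerns group schemes which, for $r\ge2$, are not reduced, not commutative and not linearly reductive.

\begin{cor}[Corollary \ref{cor:Frob}]
Suppose that $k$ has characteristic $p>0$. Let $q>1$ be a power of $p$, and let $G$ be the kernel of the $q$-th power Frobenius of $\GL_{r,k}$. Let $G$ act on $r\times n$ matrices by left multiplication, where $n>r$. Then $\Mst(\AA^{rn}_k/G)$ is finite if and only if $n>q(r-1)$, and in that case
\[
\Mst(\AA_k^{rn}/G)=\LL^{rn}\prod_{i=0}^{r-1}\frac{1-\LL^{i-n}}{1-\LL^{i-n/q}}.
\]
\end{cor}

The $\alpha_p$-formula of \cite{PYR} also follows by a short computation (Example \ref{ex:alpha}).

\subsection{Untwisting by frames}

The construction in \cite{Y24} starts from a moduli stack of twisted disks and a Hom stack over it. We proceed in the opposite order. A dense open substack of $\cX_K$ has a vector bundle of some rank $r$ whose frame bundle is an affine variety $Y$. The fiber of this vector bundle at each $K_F$-point contains a distinguished lattice, its tuning module. The frames which are bases of the tuning module form a countable union of cylinders in $Y(K_F)$, and they form a $\GL_r(O_F)$-torsor over the $K_F$-points of the stack. We define the measure as their volume divided by $\{\GL_r\}$.

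Once this is shown to be independent of all choices, Theorems \ref{thm:A} to \ref{thm:C} follow quickly. The moduli of torsors and the description by jets are then deduced from the geometry of $Y$.

\subsection{Related topics}

Tuning modules come from \cite{WY,Y24}, and their use goes back to \cite{DL}. Related lattices define the heights on stacks of \cite{ESZB}. Volumes of $K$-varieties with a differential form are due to Loeser and Sebag \cite{LS}, and dividing by $\{\GL_r\}$ is how Ekedahl \cite{Eke} defines classes of stacks. Replacing twisted arcs by ordinary points of an auxiliary space is also the idea of the warped arcs of \cite{SU23}. For $p$-adic integration on quotient stacks, see \cite{GWZ}. In equal characteristic, stratified moduli spaces of torsors under \'etale group schemes were constructed in \cite{TYII}.

We note the limits of our results. We treat algebraic stacks, whereas \cite{Y24} also allows formal ones. We do not glue the strata of Theorem \ref{thm:D} into a single algebraic stack. In the linearly reductive case, \cite{SU26} gives a more explicit formula, without the relation on universal homeomorphisms.

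\subsection{Terminology, notation and convention}

We fix a uniformizer $t$ of $O$. When $k$ has characteristic zero, ``perfect'' means reduced. For a perfect $k$-algebra $R$, we put $O_R:=R\tb$ in equal characteristic and $O_R:=W(R)\otimes_{W(k)}O$ in mixed characteristic. We put $K_R:=O_R[1/t]$. Each element of $O_R$ has a unique Teichm\"uller expansion $\sum[a_i]t^i$.

The letter $\kappa$ denotes a perfect field containing $k$, and $F$ an algebraically closed one. We write $\overline K_F$ for an algebraic closure of $K_F$ and $\overline O_F$ for its valuation ring, and we normalize $\ord t=1$.

An \emph{$O$-stack of dimension $d$} is an algebraic stack with finite diagonal, flat and of finite type over $O$, whose generic fiber is generically smooth of pure dimension $d$. A variety or stack over $k$ is regarded as one over $k\tb$ by base change. A morphism of $O$-stacks is \emph{birational} if it identifies dense open substacks of the generic fibers. Braces denote classes in Grothendieck rings, and square brackets denote quotient stacks.

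\section{Motivic integration over varieties}\label{sec:var}

In this section, we fix the coefficient ring and collect what we need about volumes on smooth $K$-varieties.

\subsection{Grothendieck rings}

A \emph{constructible set} is a constructible subset of a $k$-variety, regarded as a functor on the fields $F$. A map is \emph{constructible} if its graph is. These are the sets and maps definable over $k$ in algebraically closed fields. Thus conditions with quantifiers define constructible sets, by Chevalley's theorem. The quotient of a constructible set by a constructible equivalence relation is a constructible set, by elimination of imaginaries \cite{Poi}. Teichm\"uller expansions make $O_F/(t^n)$ a constructible ring.

The Grothendieck ring of constructible sets modulo constructible bijections is the quotient of $K_0(\mathbf{Var}_k)$ by universal homeomorphisms. We fix a sufficiently divisible integer $\varrho>0$, so that all exponents below lie in $\frac1\varrho\ZZ$. Adjoining $\LL^{\pm1/\varrho}$ gives a ring $\cM_k$, whose completion for the dimension filtration is $\hM$.

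A countable sum $\sum\{D_i\}\LL^{a_i}$ has its value in $\hM$ if $\dim D_i+a_i\to-\infty$. Otherwise we give it the value $\infty$. For a finite sum, the Poincar\'e polynomial determines $\max(\dim D_i+a_i)$. Hence the value of a countable sum is unchanged by regrouping its terms.

\begin{lem}\label{lem:fiber}
Let $E_1,\dots,E_l$ be constructible sets over a constructible set $D$, and let $\alpha\in\cM_k$. Suppose that $\sum_i\{(E_i)_\xi\}\LL^{a_i}=\alpha$ in $\cM_\kappa$ for all $\kappa$ and all $\xi\in D(\kappa)$. Then $\sum_i\{E_i\}\LL^{a_i}=\alpha\{D\}$.
\end{lem}

\begin{proof}
Take for $\xi$ a generic point of $D$, with $\kappa$ the perfect closure of its residue field. The equality at $\xi$ involves finitely many varieties and constructible bijections, so it spreads out to a neighborhood of $\xi$. We conclude by Noetherian induction.
\end{proof}

Let $S$ be a constructible group of the form $\GL_r(O_F/(t^{m+1}))$. Its class $\{\GL_r\}\LL^{mr^2}$ is invertible in $\hM$. An \emph{$S$-torsor} is a constructible map with a constructible $S$-action which is simply transitive on every fiber.

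\begin{lem}\label{lem:torsor}
\begin{enumerate}
\item If $E\to D$ is an $S$-torsor, then $\{E\}=\{S\}\{D\}$.
\item Let a finite group $\Gamma$ act on a constructible set $A$. There is a class $\{[A/\Gamma]\}\in\hM$ such that $\{E/\Gamma\}=\{S\}\{[A/\Gamma]\}$ for every $S$ and every $\Gamma$-equivariant $S$-torsor $E\to A$ with $\Gamma$ acting freely on $E$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By Hilbert's Theorem 90, the fiber over a $\kappa$-point has a $\kappa$-point, so it is isomorphic to $S$. Apply Lemma \ref{lem:fiber}.

(2) An embedding $\Gamma\subset\GL_r(k)$ gives one such torsor, namely $A\times\GL_r$. Given two of them, $E$ and $E'$, apply (1) to both projections of $(E\times_AE')/\Gamma$.
\end{proof}

For a variety $A$, this is the class of the quotient stack in the sense of \cite{Eke}.

\subsection{Cylinders and volumes}

Let $T$ be an affine $K$-scheme of finite type, and put $LT(F):=T(K_F)$. A \emph{subset} $A\subset LT$ consists of subsets $A(F)\subset LT(F)$ such that $A(F)$ is the preimage of $A(F')$ whenever $F\subset F'$. Embed $T$ in $\AA^N_K$. A \emph{cylinder} is a subset of the form
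\[
\{y\in T(K_F)\cap t^{-a}O_F^N\mid y\bmod t^b\in D\},
\]
with $D$ constructible. Its images modulo powers of $t$ are its \emph{truncations}. A subset is \emph{measurable} if it is a countable union of cylinders, and a function is \emph{measurable} if its fibers are.

A \emph{metric} on a line bundle $\cN$ over $A$ assigns to each $y\in A(F)$ a $\QQ$-valued function $\ord_y$ on the nonzero vectors of $y^*\cN\otimes\overline K_F$, with $\ord_y(a\tau)=\ord a+\ord_y\tau$. It is \emph{measurable} if $y\mapsto\ord_y\tau$ is measurable for each local generator $\tau$ of $\cN$.

We use the following standard facts; see \cite{LS,NS} and \cite[Chs.~5--7]{CLNS}.
\begin{enumerate}
\item[(V1)] Cylinders do not depend on the embedding, and they are stable under finite unions, intersections and differences. If countably many cylinders cover a cylinder, then finitely many do. The preimage of a cylinder under a morphism meets every cylinder in a cylinder. Open immersions and projections $T\times\AA^s\to T$ send cylinders to cylinders.
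\item[(V2)] Let $T$ be smooth of pure dimension $n$. A \emph{chart} is a smooth $O$-scheme $Z$ of finite type with an open immersion $Z_K\to T$. By N\'eron smoothening, every cylinder is a finite disjoint union of sets
\[
B=\{z\in Z(O_F)\mid z\bmod t^{m+1}\in B_m\},
\]
with $Z$ a chart and $B_m$ constructible. In particular, its truncations are constructible. Given a measurable set $A$ and a measurable metric on $\omega_T$, write $A$ as a countable disjoint union of such sets $B$, on each of which a generator of $\omega_{Z/O}$ has constant order $c$. The \emph{volume}
\[
\vol(A):=\sum\{B_m\}\LL^{-mn+c}
\]
is independent of all choices. For a cylinder, it is well defined already in $\cM_k$.
\item[(V3)] The volume does not change if $T$ is replaced by a dense affine open subscheme.
\item[(V4)] Let $Z$ be a flat $O$-scheme of finite type whose generic fiber is generically smooth of pure dimension $n$. At $z\in Z(O_F)$, give order zero to a generator of $z^*\Omega^n_{Z/O}$ modulo torsion. Then $\vol$ is the usual motivic measure on the arcs of $Z$. Suppose that a $k$-rational $m$-jet lifts to an arc along which the Jacobian ideal of $Z$ has order at most $e$, and that $m\ge2e$. Then the arcs above this jet have volume $\LL^{-mn}$ in $\cM_k$.
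\end{enumerate}

We define $\int_A\LL^h$ as the volume of $A$ for the metric $\ord+h$. On $\AA^s$ and $\GL_s$, we give order zero to the standard invariant forms. Thus $\vol(O^s)=\LL^s$ and $\vol(\GL_s(O))=\{\GL_s\}$.

We often use Lemma \ref{lem:fiber} in the following form. Suppose that a cylinder $B$ maps to a constructible set $D$ through a constructible map on a truncation. If the fiber over every $\kappa$-point has volume $\alpha$ in $\cM_\kappa$, then $\vol(B)=\alpha\{D\}$.

The next lemma is a form of the classical change of variables formula. We include its proof because we assume injectivity only over algebraically closed residue fields.

\begin{lem}\label{lem:etale}
Let $\phi\colon T'\to T$ be an \'etale morphism of smooth affine $K$-schemes, and let $B\subset LT'$ be a cylinder. Then $\phi(B)$ is a cylinder. If $\phi$ is injective on $B(F)$ for every $F$, then $\vol(B)=\vol(\phi(B))$ for any measurable metric on $\omega_T$ and its pullback.
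\end{lem}

\begin{proof}
After decomposing $B$, we may assume that $B$ lies in a chart $Z'$, that $\phi$ extends to a morphism of charts $Z'\to Z$, and that both charts have \'etale coordinates. We may also assume that the Jacobian determinant has constant order $e$ on $B$, and that the metric is constant as in (V2). For large $l$ and $z\in B$, Hensel's lemma shows that
\[
\phi(z+t^{l-e}O_F^n)\supset\phi(z)+t^lO_F^n .
\]
Hence $\phi(B)$ is the preimage of its truncation modulo $t^l$, and so it is a cylinder.

Suppose that $\phi$ is injective on $B$. A $\kappa$-point of this truncation lifts to $Z(O_\kappa)$. The unique preimage $z\in B$ of the lift is Galois invariant, so $z\in Z'(O_\kappa)$. By injectivity and the displayed inclusion, the fiber of $B\bmod t^l$ over our point lies in the class of $z$ modulo $t^{l-e}$. On this class, $\phi$ is affine linear modulo $t^l$. So the fiber is isomorphic to the kernel of $d\phi_z$ on $(t^{l-e}O_F/t^lO_F)^n$, whose class is $\LL^e$. This cancels the factor $\LL^{-e}$ by which the orders of the generators of $\omega_{Z'/O}$ and $\omega_{Z/O}$ change the volume.
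\end{proof}

\begin{lem}\label{lem:lattice}
Let $T$ be smooth, with a measurable metric on $\omega_T$. Let $B'\subset L(T\times\AA^s)$ be a cylinder with image $B\subset LT$. Suppose that its fiber over each $y\in B(F)$ is a coset of an $O_F$-lattice $\Lambda_y\subset K_F^s$.
\begin{enumerate}
\item The function $\ell(y):=\ord\det\Lambda_y$ is measurable, and $\vol(B')=\int_B\LL^{s-\ell}$.
\item The set of $(y,g)\in L(T\times\GL_s)$ with $y\in B$ and $gO_F^s=\Lambda_y$ is a cylinder of volume $\{\GL_s\}\vol(B)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $B'$ is a cylinder, there is $a$ with $t^aO_F^s\subset\Lambda_y\subset t^{-a}O_F^s$ for all $y$. Moreover, the coset depends only on a truncation of $y$. By Chevalley's theorem, the fibers of $\ell$ and the set in (2) are cylinders.

We may assume that $B$ is as in (V2), that $\ell$ is constant, and that the coset depends only on the image of $y$ in $B_m$. Over $\xi\in B_m(\kappa)$ the coset is Galois stable. By Galois descent it has the form $w_0+g_0O_F^s$, with $w_0\in K_\kappa^s$ and $g_0\in\GL_s(K_\kappa)$. The fibers over $\xi$ of our two sets are therefore the products of the fiber of $B$ with $w_0+g_0O_F^s$ and with $g_0\GL_s(O_F)$. These factors have volumes $\LL^{s-\ell}$ and $\{\GL_s\}$. Apply Lemma \ref{lem:fiber}.
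\end{proof}

\section{Tuning modules and volumes on stacks}\label{sec:tuning}

In this section, we define volumes of sets of $K_F$-points of smooth $K$-stacks. No model over $O$ is involved yet.

For a stack $\cU$ of finite type over $K$, let $L\cU(F)$ be the groupoid $\cU(K_F)$. Subsets of $L\cU$ and metrics are defined as before, and are required to be invariant under isomorphisms. If $\cU$ is smooth, its canonical bundle is defined by $\omega_U=\omega_\cU|_U\otimes\det\Omega_{U/\cU}$ for smooth morphisms $U\to\cU$.

\begin{defn}
A smooth $K$-stack of finite type and pure dimension with finite diagonal is \emph{small} if it admits a finite locally free surjection from an affine scheme.
\end{defn}

\begin{defn}\label{def:balls}
Let $\cW$ be a vector bundle of rank $s$ on $\cU$, and let $\cU'\to\cU$ be a $\cW$-torsor. A subset $A'\subset L\cU'$ is a \emph{family of balls} if the following two conditions hold.
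\begin{enumerate}
\item Its fiber over each $x\in\cU(K_F)$ is empty or a coset of an $O_F$-lattice in $x^*\cW$.
\item Let $T\to\cU$ be a morphism from an affine $K$-scheme of finite type, with a trivialization $\cU'_T\cong T\times\AA^s$. Then the part of $A'$ over any cylinder of $LT$ is a cylinder.
\end{enumerate}
A \emph{tuning system} on $\cW$ is a family of balls $\Xi\subset L\cW$ containing the zero section. Its fibers $\Xi_x$ are called \emph{tuning modules}.
\end{defn}

The pullback of a tuning system by any morphism is again a tuning system. We call a vector bundle \emph{faithful} if the stabilizer group schemes act faithfully on its fibers.

\begin{lem}\label{lem:small}
\begin{enumerate}
\item Every smooth $K$-stack of finite type and pure dimension with finite diagonal has a dense small open substack.
\item A small stack has a faithful vector bundle. The frame bundle of any faithful vector bundle on it is a smooth affine scheme.
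\item Let $\rho\colon W\to\cU$ be a finite locally free surjection from an affine scheme. Let $\cV$ be a vector bundle on $\cU$, and let $\lambda_1,\dots,\lambda_l$ generate $\rho^*\cV^\vee$. Then
\[
\Xi_x:=\{w\in x^*\cV\mid\lambda_j(u)(w)\in\overline O_F\text{ for all $j$ and all }u\in W_x(\overline K_F)\}
\]
defines a tuning system on $\cV$. Here $W_x$ is the fiber of $\rho$ over $x$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \cite[Th.~2.7]{EHKV}, there is a finite surjection onto the stack from a scheme $W$. It is flat over a dense open substack. The coarse moduli space exists by \cite{KM}, and $W$ is finite over it. Restrict to a dense affine open subscheme of the coarse space over which the cover is flat.

(2) Take $\rho$ as in (3). The stabilizers act freely on the fibers of $\rho$, so $\rho_*\cO_W$ is faithful. The frame bundle of a faithful bundle $\cV$ is a smooth algebraic space. It has a finite locally free cover by the frame bundle of $\rho^*\cV$, which is affine. Hence it is affine \cite[Tag 03BM]{Stacks}.

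(3) Clearly $\Xi_x$ is an $O_F$-module. The $\lambda_j$ are functions on $\cV\times_\cU W$. The coefficients $f_i$ of their characteristic polynomials for $\cV\times_\cU W\to\cV$ are functions on $\cV$. We have $w\in\Xi_x$ if and only if all $f_i(x,w)$ lie in $O_F$.

Take $T\to\cU$ and a trivialization of $\cV_T$. Each coordinate of $w$ is a linear combination of the $\lambda_j$ with coefficients in $\cO(W_T)$, and this ring is finite over $\cO(T)$. So the modules $\Xi_y$ are uniformly bounded as $y$ runs over a cylinder. On a bounded set, integrality of the $f_i$ is a cylinder condition. This proves condition (2) of Definition \ref{def:balls}. It also shows that $\Xi_y$ is bounded and open, hence a lattice.
\end{proof}

Let $\cU$ be small. Choose a faithful vector bundle $\cV$ of rank $r$ and a tuning system $\Xi$ on it. Put $H:=\GL_r$, and let $Y\to\cU$ be the frame bundle, which is a right $H$-torsor. The invariant form on $H$ identifies $\omega_Y$ with the pullback of $\omega_\cU$. So a metric on $\omega_\cU$ induces one on $\omega_Y$.

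\begin{defn}\label{def:volume}
A frame $y\in Y(K_F)$ over $x$ is \emph{tuned} if it is an $O_F$-basis of $\Xi_x$. For $A\subset L\cU$, let $\widetilde A\subset LY$ be the set of tuned frames over $A$. We say that $A$ is a \emph{cylinder} (resp.\ \emph{measurable}) if $\widetilde A$ is. Functions and metrics on $A$ are \emph{measurable} if their pullbacks to $\widetilde A$ are. For a measurable metric on $\omega_\cU$, we put
\[
\vol(A):=\{H\}^{-1}\vol(\widetilde A).
\]
\end{defn}

Since $\Xi$ is a tuning system, the tuned frames in any cylinder of $LY$ form a cylinder.

\begin{prop}\label{prop:indep}
These notions do not depend on $(\cV,\Xi)$.
\end{prop}

\begin{proof}
Let $(\cV',\Xi')$ be another choice, with $H'$, $Y'$ and $\widetilde A'$ defined accordingly. Put $Y'':=Y\times_\cU Y'$, and let $\widetilde A''\subset LY''$ be the set of pairs of tuned frames over $A$. Then $Y''\to Y$ is the frame bundle of $\cV'|_Y$, and $\widetilde A''$ consists of the bases of $\Xi'_y$ for $y\in\widetilde A$.

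Cover $Y$ by affine open subschemes on which $\cV'$ is trivial. By Lemma \ref{lem:lattice}(2) and (V1), the set $\widetilde A''$ is a cylinder (resp.\ measurable) if and only if $\widetilde A$ is. The same holds for the fibers of functions, and hence for metrics. The lemma also gives $\vol(\widetilde A'')=\{H'\}\vol(\widetilde A)$. By symmetry, $\vol(\widetilde A'')=\{H\}\vol(\widetilde A')$.
\end{proof}

For an affine scheme, the choice $\cV=0$ gives back the volume of Section \ref{sec:var}.

\begin{prop}\label{prop:props}
Let $\cU$ be small, with a measurable metric on $\omega_\cU$ over the sets in question.
\begin{enumerate}
\item Restriction to a dense small open substack preserves measurability and volumes.
\item Let $f\colon\cU'\to\cU$ be a representable \'etale morphism of small stacks. Let $A'\subset L\cU'$ and $A\subset L\cU$ be measurable, and suppose that $f$ induces an equivalence of groupoids $A'(F)\to A(F)$ for every $F$. Then $\vol(A')=\vol(A)$ for the pullback metric.
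\item Let $\cU'\to\cU$ be a torsor under a vector bundle $\cW$ of rank $s$. Choose a measurable metric on $\det\cW$, and give $\omega_{\cU'}=\omega_\cU\otimes\det\cW^\vee$ the product metric. Let $A'\subset L\cU'$ be a family of balls with image $A$, and let $v(x)$ be the order of a generator of the determinant of the lattice at $x$. Then $A$, $A'$ and $v$ are measurable, and
\[
\vol(A')=\int_A\LL^{s-v}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
In each case, we compute on the second stack with the pullback of $(\cV,\Xi)$, as Proposition \ref{prop:indep} allows. Let $Y'\to Y$ be the induced morphism of frame bundles.

In (1), it is a dense open immersion, and (V3) applies. In (2), it is \'etale, and the equivalence of groupoids says that it maps $\widetilde{A'}$ bijectively onto $\widetilde A$. So Lemma \ref{lem:etale} applies.

In (3), the stack $\cU'$ is small because it is affine over $\cU$. Zariski locally, $Y'\to Y$ is the projection $Y\times\AA^s\to Y$. The set $\widetilde{A'}$ is the part of $A'$ over the tuned frames. Write the set of all tuned frames as a countable disjoint union of cylinders, on each of which the chosen generator of $\det\cW$ has constant order $c$. Then $v=\ell+c$ in the notation of Lemma \ref{lem:lattice}, and the product metric contributes the factor $\LL^{-c}$. Apply part (1) of that lemma.
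\end{proof}

\section{Motivic integration for twisted arcs}\label{sec:twisted}

In this section, we define the measure on twisted arcs and prove the change of variables formula. Let $\cX$ be an $O$-stack of dimension $d$.

\begin{defn}
A \emph{twisted arc} of $\cX$ is a point $x\in\cX(K_F)$ whose base change to $\overline K_F$ extends to a morphism $\bar x\colon\Spec\overline O_F\to\cX$. The image of the closed point is the \emph{center} of $x$. We denote the set of twisted arcs by $\cJ_\infty\cX\subset L\cX_K$.
\end{defn}

Since the diagonal of $\cX$ is finite, $\bar x$ is unique up to unique isomorphism. For a scheme, twisted arcs are ordinary arcs. By the valuative criterion, a $K_F$-point of a stack proper over $\cX$ is a twisted arc if and only if its image in $\cX$ is one.

We call a subset of $\cJ_\infty\cX$, a function or a metric \emph{measurable} if it is so on some dense small open substack of $\cX_K$. We compute volumes there. By Proposition \ref{prop:props}(1), the choice of the open substack does not matter.

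Let $\cN$ be a line bundle on a dense open substack of $\cX_K$. Let $\cF$ be a coherent sheaf on $\cX$ which extends $\cN^{\otimes m}$ for some $m>0$. The image of $\bar x^*\cF$ in $x^*\cN^{\otimes m}\otimes\overline K_F$ is a free $\overline O_F$-module of rank one, with generator $\sigma$ say. We obtain a metric on $\cN$ by setting
\[
\ord_x\tau:=\tfrac1m\ord(\tau^{\otimes m}/\sigma).
\]

\begin{lem}\label{lem:measurable}
The set of twisted arcs with center in a given constructible subset of $|\cX_k|$ is measurable. The metric defined by $\cF$ is measurable, and on $K_F$-points its orders have bounded denominators.
\end{lem}

\begin{proof}
Take a dense small open substack $\cU$ on which $\cN$ is defined, and $Y\to\cU$ as in Section \ref{sec:tuning}. Take a smooth surjection $U\to\cX$ from an affine scheme. The ring $\overline O_F$ is strictly henselian. So a point $y\in Y(\overline K_F)$ extends to an $\overline O_F$-point of $\cX$ if and only if it lifts to a point of the affine scheme $Y\times_\cX U$ whose image lies in $U(\overline O_F)$. The center can be read off from such a lift. So can the order of a local generator $\tau$ of $\cN|_Y$, by means of finitely many generators of $\cF|_U$. Hence our set and the function $y\mapsto\ord_y\tau$ are definable over $K$ in algebraically closed valued fields.

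This theory has quantifier elimination in the language with a sort for the value group \cite[Th.~2.1.1]{HHM}. So there are a dense affine open subscheme $Y^\circ\subset Y$ and finitely many units $g_i$ on it with the following property. On each component of $Y^\circ$, the set is defined by linear inequalities in the $\ord g_i(y)$, and the function is piecewise $\QQ$-linear in them. Thus the set and the metric are measurable on $LY^\circ$, with bounded denominators.

Both are invariant under $H(K)$, which is Zariski dense in $H$. Hence they are measurable on the open subscheme $Y^\circ H=\bigcup_{h\in H(K)}Y^\circ h$. It remains to replace $\cU$ by a dense small open substack of the image of $Y^\circ$.
\end{proof}

Let $j$ be the inclusion into $\cX$ of the smooth locus of $\cX_K$. We define a coherent subsheaf $\Omega^d_\cX\subset j_*\omega$ as follows. For a smooth morphism $U\to\cX$ of relative dimension $c$, its pullback to $U$ is the image of
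\[
\Omega^{d+c}_{U/O}\otimes(\det\Omega_{U/\cX})^{-1}.
\]
These images are compatible with smooth morphisms $U'\to U$. Indeed, locally $\Omega_{U'/O}\cong\Omega_{U/O}|_{U'}\oplus\Omega_{U'/U}$, and $\Omega^i_{U/O}$ vanishes on the smooth locus of $U_K$ for $i>d+c$.

\begin{defn}
We denote by $\ord^\cX$ the metric on $\omega$ defined by $\Omega^d_\cX$. The \emph{motivic measure} $\nu_\cX$ is the volume for this metric.
\end{defn}

By (V4), this is the usual motivic measure when $\cX$ is a scheme.

\begin{defn}
A morphism $f\colon\cY\to\cX$ of $O$-stacks is \emph{generically \'etale} if there is a dense open substack $\cU\subset\cX_K$ such that $f^{-1}(\cU)$ is dense in $\cY_K$ and $f^{-1}(\cU)\to\cU$ is representable, finite and \'etale. Its \emph{Jacobian order function} is
\[
\fj_f(y):=\ord^\cY_y(f^*\tau)-\ord^\cX_{f(y)}(\tau),
\]
where $\tau$ is any nonzero vector of $\omega$ at $f(y)$.
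\end{defn}

This function is measurable by Lemma \ref{lem:measurable}. For DM stacks, it is the function $\fj_f$ of \cite[\S8]{Y24}.

\begin{thm}\label{thm:cov}
Let $f\colon\cY\to\cX$ be a generically \'etale morphism of $O$-stacks. Let $A'\subset\cJ_\infty\cY$ and $A\subset\cJ_\infty\cX$ be measurable. Suppose that, over a dense open substack of $\cX_K$, the morphism $f$ induces equivalences $A'(F)\to A(F)$. Then, for every measurable function $h$ on $A$,
\[
\int_A\LL^h\,d\nu_\cX=\int_{A'}\LL^{h\circ f-\fj_f}\,d\nu_\cY .
\]
The hypotheses hold if $f$ is proper and birational and $A'=f^{-1}(A)$.
\end{thm}

\begin{proof}
Choose a dense small open substack $\cU\subset\cX_K$ over which $f$ is finite \'etale and induces the equivalences. Shrink it so that all the data are measurable on $\cU$ and on $f^{-1}(\cU)$. The stack $f^{-1}(\cU)$ is small, being finite over $\cU$. The pullback of the metric $\ord^\cX+h$ is $\ord^\cY+h\circ f-\fj_f$. So the formula follows from Proposition \ref{prop:props}(2).

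A proper birational morphism is an isomorphism over a dense open substack of $\cX_K$. Over that substack, it identifies the twisted arcs of $\cY$ with those of $\cX$ by the valuative criterion.
\end{proof}

\begin{rem}\label{rem:compare}
Let $O=k\tb$, and let $\cX$ be a DM stack with generically trivial stabilizers and coarse space $\pi\colon\cX\to X$. Away from a nowhere dense closed substack, both our twisted arcs and those of \cite{Y24} correspond bijectively to the arcs of $X$. Apply to $\pi$ both Theorem \ref{thm:cov} and the formula of \cite[\S11]{Y24}. We see that the image of $\nu_\cX$ in Yasuda's ring and his measure $\LL^{\fs_\cX}\mu_\cX$ both correspond to $\LL^{\fj_\pi}\mu_X$. Hence they agree.

Our measurable functions are constant on cylinders away from such a closed substack. This class contains all the order functions that occur in the theory. We shall not need the larger class obtained by approximation in \cite[Appendix]{DL}.
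\end{rem}

\section{Stringy motives and the wild McKay correspondence}\label{sec:McKay}

In this section, we apply the measure to log pairs and then to linear actions.

\begin{defn}
A \emph{log pair} $(\cX,D)$ consists of a normal $O$-stack $\cX$ and a $\QQ$-divisor $D$ such that $\omega^{[m]}_\cX(mD)$ is invertible for some $m>0$. Here $\omega_\cX^{[m]}$ is the double dual of $(\Omega^d_\cX)^{\otimes m}$. The sheaf $\omega_\cX^{[m]}(mD)$ defines a metric on $\omega$. For a constructible subset $C\subset|\cX_k|$, the \emph{stringy motive} $\Mst(\cX,D)_C$ is the volume, for this metric, of the set of twisted arcs with center in $C$. We omit $C$ if $C=|\cX_k|$, and we omit $D$ if $D=0$.

A birational morphism $f\colon(\cY,E)\to(\cX,D)$ is \emph{crepant} if the generic identification of forms extends to an isomorphism $f^*\omega^{[m]}_\cX(mD)\cong\omega_\cY^{[m]}(mE)$ for some $m>0$.
\end{defn}

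Equivalently, $\Mst(\cX,D)_C=\int\LL^{\mathfrak f}\,d\nu_\cX$, where $\mathfrak f$ is the order of a generator of $\Omega^d_\cX$ in the new metric. For a scheme, this is the usual definition.

\begin{thm}\label{thm:crepant}
If $f\colon(\cY,E)\to(\cX,D)$ is a crepant proper birational morphism, then $\Mst(\cY,E)_{f^{-1}(C)}=\Mst(\cX,D)_C$.
\end{thm}

\begin{proof}
Crepancy gives $\mathfrak f_{(\cY,E)}=\mathfrak f_{(\cX,D)}\circ f-\fj_f$. Apply Theorem \ref{thm:cov}.
\end{proof}

Now let $G$ be a finite flat group scheme over $O$, of order $|G|$. The stack $\BG$ is smooth over $O$ of relative dimension zero, and $\BG_K$ is small. Every $G$-torsor over $K_F$ becomes trivial over $\overline K_F$, so it is a twisted arc. We put
\[
\Delta_G:=\cJ_\infty\BG=L\BG_K,\qquad\mu_G:=\nu_{\BG}.
\]

\begin{defn}
Let $V$ be a free $O$-module of rank $d$ with a linear $G$-action. For a torsor $P\in\Delta_G(F)$, let $V_P$ be the twist of $V\otimes K_F$ by $P$. A point of $P(\overline K_F)$ identifies $V_P\otimes\overline K_F$ with $V\otimes\overline K_F$. We put
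\[
\Xi_P:=V_P\cap(V\otimes\overline O_F),\qquad v(P):=\ord\det(\xi_1,\dots,\xi_d),
\]
where $\xi_1,\dots,\xi_d$ is an $O_F$-basis of $\Xi_P$ and the determinant is taken in $V\otimes\overline O_F$.
\end{defn}

Since $G(\overline K_F)=G(\overline O_F)$, neither object depends on the chosen point. Lemma \ref{lem:small}(3), applied to $\Spec K\to\BG_K$, shows that $\Xi$ is a tuning system. For a finite group, these are the tuning module and the function $v$ of \cite{WY,Y24}.

Every character $\chi$ of $G$ satisfies $\chi^{|G|}=1$. This follows by taking determinants in the isomorphism $\chi\otimes\cO(G)\cong\cO(G)$. In particular, $v$ takes values in $\frac1{|G|}\ZZ_{\ge0}$.

\begin{lem}\label{lem:bounded}
If $V_K$ is faithful, then the fibers of $v$ and the sets $\{v\le a\}$ are cylinders.
\end{lem}

\begin{proof}
The frame bundle is $Y=G_K\backslash\GL(V_K)$. A tuned frame $y$ is the image of a matrix $g$ with entries in $\overline O_F$, and $v=\ord\det g$. If $v\le a$, then $g$ and $g^{-1}$ are bounded, and hence so is $y$. On a bounded set, being tuned is a cylinder condition. So is prescribing $v$, because $\det^{|G|}$ descends to a unit on $Y$.
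\end{proof}

\begin{thm}\label{thm:McKay}
Let $G$ act linearly on $\AA^d_O$ through $V$.
\begin{enumerate}
\item We have $\Mst([\AA^d_O/G])=\int_{\Delta_G}\LL^{d-v}\,d\mu_G$.
\item Suppose that $G$ acts freely on a dense open subset of $\AA^d_K$, and put $X:=\AA^d_O/G$. There is a $\QQ$-divisor $D$ on $X$ for which $[\AA^d_O/G]\to(X,D)$ is crepant, and
\[
\Mst(X,D)=\int_{\Delta_G}\LL^{d-v}\,d\mu_G .
\]
If the action on $\AA^d_O$ is free in codimension one, then $D=0$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) The stack $\cX:=[\AA^d_O/G]$ is the vector bundle over $\BG$ defined by $V$. It is smooth over $O$, and $\omega_\cX$ is the pullback of $\omega_{\BG}\otimes\det V^\vee$. So its metric is the product metric. A $K_F$-point of $\cX$ is a pair $(P,w)$ with $w\in V_P$, and it is a twisted arc exactly when $w\in\Xi_P$. Thus $\cJ_\infty\cX$ is the family of balls $\Xi$, and Proposition \ref{prop:props}(3) gives the formula.

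(2) The scheme $X$ is normal, and $\cX\to X$ is proper and birational. The line bundle $\omega_\cX$ is given by a character of $G$, so $\omega_\cX^{\otimes|G|}$ has a generator $\tau$. Regard $\tau$ as a rational section of $\omega_X^{[|G|]}$, and put $D:=-\operatorname{div}(\tau)/|G|$. Then $\omega_X^{[|G|]}(|G|D)$ is free on $\tau$, so the morphism is crepant. The formula follows from (1) and Theorem \ref{thm:crepant}. If the action is free in codimension one, then $\cX\to X$ is an isomorphism in codimension one, and $D=0$.
\end{proof}

\section{Formal torsors and twisted jets}\label{sec:torsors}

In this section, we suppose that $G_K$ is \'etale. We construct the strata of $\Delta_G$ and show that the measure is computed by twisted jets.

Fix a representation $V$ of rank $r$ such that $G\to H:=\GL(V)$ is a closed immersion. The quotient $G\backslash H$ is smooth and affine over $O$. Its generic fiber $Y$ is the frame bundle of $V$ over $\BG_K$. Let $H_m$ be the kernel of $H(O_F)\to H(O_F/(t^{m+1}))$.

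\subsection{Strata}

\begin{defn}
A \emph{stratum} is a triple $(C,\Gamma,P)$ of the following kind. The scheme $C=\Spec R$ is the perfection of an affine $k$-scheme of finite type, $\Gamma$ is a finite group acting on $C$, and $P$ is a $\Gamma$-equivariant $G$-torsor over $K_R$. We require the functor
\[
[C(F)/\Gamma]\to\BG(K_F),\qquad c\mapsto P_c,
\]
to be fully faithful for every $F$. We also call its image in $\Delta_G$ a stratum, and denote it by $[C/\Gamma]$.
\end{defn}

The ring $R$ is the perfection of a finitely generated $\Gamma$-stable subalgebra. So $[C/\Gamma]$ is the perfection of a DM stack of finite type.

\begin{lem}\label{lem:orbits}
Let $B\subset LY$ be a cylinder stable under $H(O_F)$.
\begin{enumerate}
\item For each $m$, there is $n$ such that points of $B$ which are congruent modulo $t^n$ lie in the same $H_m$-orbit. The quotient $B/H_m$ is a constructible set.
\item For large $m$, the group $H_m$ acts freely on $B$, and every $\kappa$-point of $B/H_m$ comes from a point of $Y(K_\kappa)$.
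\end{enumerate}
\end{lem}

\begin{proof}
(1) The morphism $Y\times H\to Y\times Y$, $(y,h)\mapsto(y,yh)$, is \'etale. By Lemma \ref{lem:etale}, the image of $B\times H_m$ is a cylinder. This cylinder is the orbit relation, and it contains the diagonal. So the relation contains congruence modulo some $t^n$, and it comes from a constructible equivalence relation on a truncation of $B$.

(2) The scheme $\{(y,h)\mid yh=y\}$ is \'etale over $Y$, so the identity section is open and closed in it. On the complement, the entries of $h-1$ generate the unit ideal. The coefficients of such a relation are bounded on $B\times H(O_F)$. Therefore no nontrivial stabilizing element lies in $H_m$ for large $m$.

Now take a Galois stable $H_m$-orbit, with $F=\bar\kappa$. Its quotient by $H_{m+1}$ is a torsor under $H_m/H_{m+1}\cong\bar\kappa^{r^2}$. By the additive form of Hilbert's Theorem 90, it contains a Galois stable $H_{m+1}$-orbit. Iterating, we get nested orbits whose intersection is one point. This point is Galois invariant, so it lies in $Y(K_\kappa)$.
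\end{proof}

\begin{lem}\label{lem:sections}
Let $R$ be the perfection of a finitely generated $k$-algebra, and let $E$ be a finite \'etale $K_R$-scheme. The functor $R'\mapsto E(K_{R'})$ on perfect $R$-algebras is represented by the perfection of an affine $R$-scheme of finite type.
\end{lem}

\begin{proof}
Write $E=\Spec K_R[x_1,\dots,x_n]/(f_1,\dots,f_n)$ with invertible Jacobian determinant $J$ \cite[Tag 00U9]{Stacks}. After rescaling, the $x_i$ are integral over $O_R$ and the $f_i$ have coefficients in $O_R$. Choose $e$ such that $t^e$ lies in the ideal $(J,f_1,\dots,f_n)$ of $O_R[x]$. Since $R'$ is reduced, $O_{R'}$ is integrally closed in $K_{R'}$. So our functor $I$ is the functor of solutions of $f=0$ in $O_{R'}^n$.

Let $I'$ be the functor of solutions modulo $t^{2e+1}$. It is represented by the perfection of an affine $R$-scheme of finite type. If $f(x)\equiv0$ modulo $t^{2e+1}$, then $J(x)$ divides $t^e$. By Newton's method, there is then a unique exact solution congruent to $x$ modulo $t^{e+1}$. This gives a retraction $I'\to I$ of the reduction map $I\to I'$. Thus $I$ is the fixed locus of an idempotent endomorphism of $I'$, and so it is a closed subscheme of $I'$.
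\end{proof}

\begin{thm}\label{thm:strata}
Every cylinder of $\Delta_G$ is a finite disjoint union of strata. The space $\Delta_G$ is a countable disjoint union of cylinders. If $K$ has characteristic zero, then $\Delta_G$ is itself a cylinder.
\end{thm}

\begin{proof}
Let $A$ be a cylinder, and put $B:=\widetilde A$. Decompose $B$ as in (V2), stratify its sets of jets by affine schemes, and lift the jets using the smoothness of the charts. We get the perfection $C_0=\Spec R_0$ of an affine scheme of finite type, and a point $y\in Y(K_{R_0})$. The values $y(c)$ lie in $B$ and meet every congruence class of $B$ modulo a prescribed power of $t$. Let $P$ be the torsor over $K_{R_0}$ defined by $y$. By Lemma \ref{lem:orbits}(1), we can arrange that every torsor in $A$ is a fiber of $P$.

Isomorphisms of torsors preserve tuning modules. So $P_c\cong P_{c'}$ if and only if $y(c')\in y(c)H(O_F)$. This is a constructible equivalence relation on $C_0$. We claim that some constructible subset meets each class in a finite nonempty set.

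To see this, embed $C_0$ in an affine space and fix an infinite sequence of distinct closed points of $\AA^1_k$. The image of a class under the first coordinate is finite or cofinite. In the second case, keep only the part of the class over the first point of our sequence which is contained in this image. Repeat this with the other coordinates. The complements of the cofinite images have bounded size, so only finitely many points of the sequence are used. Hence the resulting subset is constructible, which proves the claim.

Replace $C_0$ by a disjoint union of affine locally closed pieces of this subset. Then, for each $c\in C_0(F)$, the set
\[
\Sigma(c):=\{(c',\theta)\mid c'\in C_0(F),\ \theta\colon P_c\xrightarrow{\sim}P_{c'}\}
\]
is finite. The isomorphism scheme of two $G$-torsors is finite and \'etale. So Lemma \ref{lem:sections} shows that the triples $(c,c',\theta)$ are represented by the perfection $I$ of an affine scheme of finite type. In particular, $\sharp\Sigma(c)$ takes finitely many values, and it depends only on the isomorphism class of $P_c$.

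Let $n$ be one of these values. Let $I_n$ parametrize the tuples $(c_1,\dots,c_n)$ together with isomorphisms $\theta_{ij}\colon P_{c_i}\to P_{c_j}$ satisfying the cocycle condition. It is a fiber product of copies of $I$, and $S_n$ acts on it. The torsors $P_{c_i}$, identified by the $\theta_{ij}$, form an $S_n$-equivariant family over $I_n$. Let $C\subset I_n$ be the set of tuples for which the pairs $(c_j,\theta_{1j})$ list each element of $\Sigma(c_1)$ exactly once. This set is constructible and $S_n$-stable.

A point of $C$ is thus a torsor in $A$ together with a numbering of its set $\Sigma$. An isomorphism between the torsors of two such points identifies their sets $\Sigma$, and so it is induced by a unique permutation. Therefore $[C(F)/S_n]\to\BG(K_F)$ is fully faithful, and its image is the part of $A$ where $\sharp\Sigma=n$. Decomposing $C$ into $S_n$-stable affine locally closed subschemes gives the required strata.

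The second assertion follows from Lemma \ref{lem:bounded}. For the third, it suffices by the same lemma to bound $v$. A torsor $P$ has a point over an extension $K'/K_F$ of degree at most $|G|$. Let $O'$ be the valuation ring of $K'$ and $\fd$ its different. By \cite[Ch.~III, \S6]{Ser}, we have $\ord\fd<1+\ord[K':K_F]$. In characteristic zero, this is bounded independently of $P$ and $F$.

Use the point to identify $V_P\otimes K'$ with $V\otimes K'$. Let $(b_i)$ be a basis of $O'$, and let $(b_i^*)$ be the dual basis of $\fd^{-1}$. Every $w\in V\otimes O'$ can be written as
\[
w=\sum_ib_i^*\Tr(b_iw),
\]
where $\Tr\colon V_P\otimes K'\to V_P$ is the trace. Each $\Tr(b_iw)$ is a sum of conjugates of an integral vector, so it lies in $\Xi_P$. Hence $\fd\,(V\otimes O')\subset O'\Xi_P$, and $v(P)\le r\ord\fd$.
\end{proof}

\subsection{Twisted jets}

Let $W\subset\AA^r_O$ be a $G$-stable closed subscheme of the affine space of $V$, such that $\cX:=[W/G]$ is an $O$-stack of dimension $d$. Every flat affine $G$-scheme of finite type over $O$ has such an embedding, for a suitable $V$.

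A twisted arc of $\cX$ is a pair $(P,w)$ with $w\in\Xi_P\cap W_P(K_F)$, where $W_P$ is the twist of $W$ by $P$. The \emph{untwisting scheme} $W^{|P|}$ is the closure of $W_P$ in the affine space over $O_F$ whose set of points is $\Xi_P$. Thus $w$ is an arc of $W^{|P|}$. The \emph{twisted $n$-jet} of $(P,w)$ is the pair $(P,w\bmod t^{n+1}\Xi_P)$.

Suppose that $W_P$ is smooth at $w$. Let $\tau$ generate $w^*\Omega^d_{W^{|P|}/O_F}$ modulo torsion. The \'etale morphism $W_P\to\cX_{K_F}$ makes $\tau$ a vector of $\omega_\cX$. We define the \emph{shift function} by
\[
\fs(P,w):=\ord^\cX\tau .
\]
In the coordinates $u_1,\dots,u_r$ given by a tuned frame, $\fs$ is the minimum of the orders of the forms $du_{i_1}\wedge\dots\wedge du_{i_d}$. So $\fs$ is measurable. These definitions follow \cite{Y24}.

\begin{thm}\label{thm:jets}
Let $(C,\Gamma,P)$ be a stratum.
\begin{enumerate}
\item It is a cylinder of $\Delta_G$, and $\mu_G([C/\Gamma])=\{[C/\Gamma]\}\LL^{-\delta}$.
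\item Let $\cU\subset\cX_K$ be a dense small open substack on which $\cJ_\infty\cX$ and $\ord^\cX$ are measurable. Let $A\subset L\cU$ be a cylinder of twisted arcs over $[C/\Gamma]$ on which $\fs$ is constant. Put
\[
A_n:=\{(c,w\bmod t^{n+1}\Xi_{P_c})\mid c\in C,\ (P_c,w)\in A\}.
\]
For large $n$, the set $A_n$ is constructible, and
\[
\nu_\cX(A)=\{[A_n/\Gamma]\}\,\LL^{-nd+\fs}.
\]
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: frames over the stratum.} We claim that $C$ is a finite disjoint union of affine locally closed subschemes $\Spec R'$, over each of which $P$ is induced by a point $y_0\in Y(K_{R'})$ whose values are all tuned.

By Noetherian induction, it suffices to treat a dense open subscheme of an integral $\Spec R'$. The ring $\varinjlim_{f\neq0}K_{R'[1/f]}$ is a field, since a series becomes a unit once its leading coefficient is inverted. So the projective module $V_P$ is free after shrinking, and we get some frame. At the generic point, the tuning module is Galois stable. It therefore has a basis whose coordinates have finite Teichm\"uller expansions over the function field. After shrinking again, this basis is defined over $R'$. It is then tuned at every point of a dense open subset, because being tuned is a constructible condition. This proves the claim.

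Put $S:=H(O_F/(t^{n+1}))$. Let $T_n$ be the set of pairs consisting of a point $c\in C$ and a basis of $\Xi_{P_c}/t^{n+1}\Xi_{P_c}$. By the claim, $T_n$ is a constructible $S$-torsor over $C$, and $\Gamma$ acts on it constructibly.

Let $B\subset LY$ be the set of tuned frames over the stratum. It is the union of the orbits $y_0(c)H(O_F)$. The points $y_0(c)$ are bounded, so $B$ lies in the cylinder $B_0$ of tuned frames with $v\le a$, for some $a$. It is the preimage of the image of the constructible map $T_n\to B_0/H_n$. Hence $B$ is a cylinder.

Full faithfulness shows that $T_n/\Gamma\to B/H_n$ is bijective. Take $n$ so large that $H_n$ acts freely on $B$. Then $\Gamma$ acts freely on $T_n$. Indeed, an element fixing a point of $T_n$ is an automorphism of some $P_c$ which acts on a tuned frame through $H_n$, and so it is trivial.

\emph{Step 2: frames over $A$.} Compute $\nu_\cX$ with the pullback of $(V,\Xi)$. The frame bundle of $\cU$ is an open subscheme of the closed subscheme $Y':=Y\times_{\BG}\cX\subset Y\times\AA^r$. A point of $\widetilde A$ is a pair $(y,u)\in B\times O_F^r$, where $u$ is the coordinate vector of $w$ in the frame $y$. The group $H$ acts by $(y,u)h=(yh,h^{-1}u)$. Let $D$ be the image of $\widetilde A$ in
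\[
(B/H_n)\times(O_F/(t^{n+1}))^r .
\]
It is constructible. The fibers of the map to this product shrink uniformly as $n$ grows, and $\widetilde A$ is a cylinder. So for large $n$, the set $\widetilde A$ is the full preimage of $D$ in $LY'$.

Let $E$ be the preimage of $D$ in $T_n\times(O_F/(t^{n+1}))^r$. It is an $S$-torsor over $A_n$. The group $\Gamma$ acts freely on it, and $E/\Gamma=D$. Thus $A_n$ is constructible, and Lemma \ref{lem:torsor} gives
\begin{equation}\label{eq:D}
\{D\}=\{H\}\,\LL^{nr^2}\{[A_n/\Gamma]\}.
\end{equation}

\emph{Step 3: the fibers over $D$.} By Lemma \ref{lem:orbits}(2), a $\kappa$-point of $D$ is represented by a frame $y\in Y(K_\kappa)$ and a $\kappa$-rational $n$-jet $\xi$ of the untwisting scheme $Z:=W^{|P_y|}\subset\AA^r_{O_\kappa}$. The morphism
\[
H\times W_{P_y}\to Y'_{K_\kappa},\qquad(h,u)\mapsto(yh,h^{-1}u),
\]
is \'etale. It maps the product of $H_n$ with the set of arcs of $Z$ above $\xi$ bijectively onto the fiber of $\widetilde A$.

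The Jacobian ideal of $Z$ has bounded order along these arcs, uniformly on $\widetilde A$. To see this, note that $Y'$ is defined by equations in $u$ whose coefficients are regular functions of $y$, and so are bounded on $B$. A fixed power of $t$ times these equations lies in the ideal of $Z$. Their Jacobian minors of size $r-d$ generate the unit ideal on the frame bundle of $\cU$. The ideal of minors therefore has bounded order on the cylinder $\widetilde A$.

So for large $n$, (V4) applies over $\kappa$ to all these jets. The group $H_n$ has volume $\LL^{-nr^2}$. By the definition of $\fs$, the metric $\ord^\cX$ exceeds the metric of (V4) on $Z$ by $\fs$. By Lemma \ref{lem:etale}, every fiber has volume $\LL^{-nr^2-nd+\fs}$. Lemma \ref{lem:fiber} and \eqref{eq:D} now give
\[
\nu_\cX(A)=\{H\}^{-1}\{D\}\LL^{-nr^2-nd+\fs}=\{[A_n/\Gamma]\}\LL^{-nd+\fs}.
\]
This proves (2).

\emph{Step 4: the case of $\BG$.} Take for $W$ the origin, and for $A$ the stratum, which is a cylinder by Step 1. Then $d=0$, $A_n=C$, and $\tau$ is the canonical section $1$ of $\omega_{\BG_K}$. The $G$-torsor $H\to G\backslash H$ is a morphism of smooth $O$-schemes whose Jacobian determinant has order $\delta$. So a generator of the canonical bundle of $G\backslash H$ pulls back to $t^\delta$ times a generator on $H$. This means that $t^\delta\cdot1$ generates $\omega_{\BG}$ at the trivial torsor. Every twisted arc is trivial over $\overline O_F$, so $\fs=-\delta$ everywhere. Now (1) follows from (2).
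\end{proof}

Theorem \ref{thm:D} follows. Indeed, by (V1), the function $v$ of any representation takes finitely many values on a cylinder, and its fibers there are cylinders. We apply Theorem \ref{thm:strata} to these fibers, and then Theorems \ref{thm:jets}(1) and \ref{thm:McKay}.

\begin{rem}
We have $\{[C/\Gamma]\}=\lim\{(C\times U)/\Gamma\}\LL^{-\dim U}$, where $U$ runs over the multiples of the regular representation of $\Gamma$. This holds because the codimension of the non-free locus tends to infinity. In the ring of \cite{Y24}, every term of this sequence equals $\{C/\Gamma\}$. So for a finite group and $O=k\tb$, Theorem \ref{thm:D} specializes to \cite[Th.~1.3]{Y24}.
\end{rem}

\section{Examples}

In this section, we apply Theorem \ref{thm:McKay} to symmetric groups, to Frobenius kernels of $\GL_r$ and to $\alpha_p$.

\begin{cor}\label{cor:Bhargava}
For every $O$, we have
\[
\int_{\Delta_{S_n}}\LL^{-\mathbf a}\,d\mu_{S_n}=\sum_{j=0}^{n-1}P(n,n-j)\LL^{-j}.
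\]
\end{cor}

\begin{proof}
We follow the argument of \cite{WY,Y17,Y24}. An $S_n$-torsor is the same as an \'etale algebra of degree $n$. The tuning module of the permutation representation is the ring of integers of this algebra, so its $v$-function is $\mathbf a/2$. For the action on $(\AA^2_O)^n$ we therefore have $v=\mathbf a$. This action is free in codimension one, and it preserves the form $\tau=\bigwedge_i(dx_i\wedge dy_i)$.

The Hilbert scheme $\mathrm{Hilb}^n(\AA^2_O)$ is smooth over $O$ with irreducible fibers \cite{Fog}. It is proper and birational over the quotient $X$. The form $\tau$ generates its canonical bundle on the generic fiber, since the Hilbert-Chow morphism is crepant in every characteristic \cite[\S7.4]{BK}. It also does so on the locus of distinct points, which is dense in the special fiber. Hence $\mathrm{Hilb}^n(\AA^2_O)\to X$ is crepant. The cell decomposition of the Hilbert scheme \cite{ES,CV} gives
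\[
\Mst(X)=\{\mathrm{Hilb}^n(\AA^2_k)\}=\sum_jP(n,n-j)\LL^{2n-j}.
\]
Compare this with Theorem \ref{thm:McKay}.
\end{proof}

For the rest of the section, let $O=k\tb$ with $k$ of characteristic $p>0$.

\begin{cor}\label{cor:Frob}
Let $G$ be the kernel of the $q$-th power Frobenius of $H=\GL_r$, acting on $r\times n$ matrices with $n>r$. If $n>q(r-1)$, then
\[
\Mst(\AA_k^{rn}/G)=\LL^{rn}\prod_{i=0}^{r-1}\frac{1-\LL^{i-n}}{1-\LL^{i-n/q}}.
\]
Otherwise the stringy motive is infinite.
\end{cor}

\begin{proof}
The action is free on matrices of rank $r$, and their complement has codimension $n-r+1\ge2$. We compute $\mu_G$ with the standard representation. Write $g^{(q)}$ for the entrywise $q$-th power of a matrix $g$. The map $g\mapsto g^{(q)}$ identifies the frame bundle $G\backslash H$ with $\GL_r$, on which $H$ acts by $y\cdot h=yh^{(q)}$.

The metric on its canonical bundle gives order zero to the invariant form of $\GL_r$. This is clear at integral points. It follows at all points because the metric and the form are both invariant under the transitive action of $H(\overline K_F)$. In the frame $y=g^{(q)}$, the tuning module is
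\[
\Xi_y=\{u\in K_F^r\mid gu\in\overline O_F^{\,r}\}.
\]
Let $M_j$ be the set of matrices $y$ over $O_F$ with $\ord\det y=j$, and let $B_j\subset M_j$ be the set of tuned ones. Every tuned frame lies in some $B_j$. On $B_j$, the $v$-function of our representation equals $nj/q$.

Let $b_j$ be the class of the set of sublattices of $O_F^r$ of colength $j$. The Hermite normal form gives
\[
\zeta(x):=\sum_jb_jx^j=\prod_{i=0}^{r-1}(1-\LL^ix)^{-1}.
\]
Mapping $y$ to $yO_F^r$ shows that $\vol(M_j)=\{H\}b_j$.

Next, map $y\in M_j$ to the lattice $\Xi_y\supset O_F^r$. The lattices containing $O_F^r$ with colength $l$ have class $b_l$, by duality. If $hO_F^r$ is one of them, with $h\in H(K_\kappa)$, then the fiber over it is the translate $B_{j-ql}\,(h^{(q)})^{-1}$. By Lemma \ref{lem:fiber},
\[
\{H\}b_j=\sum_lb_l\vol(B_{j-ql}).
\]
Putting $\mu_j:=\{H\}^{-1}\vol(B_j)$, we get
\[
\sum_j\mu_jx^j=\frac{\zeta(x)}{\zeta(x^q)}=\prod_{i=0}^{r-1}\frac{1-\LL^ix^q}{1-\LL^ix}.
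\]
By Theorem \ref{thm:McKay}, the stringy motive is $\LL^{rn}\sum_j\mu_j\LL^{-nj/q}$. For $r=1$, this sum is finite. For $r\ge2$, the coefficient $\mu_j$ is a polynomial in $\LL$ of degree $(r-1)j$. So the sum converges exactly when $n/q>r-1$, and its value is obtained by setting $x=\LL^{-n/q}$.
\end{proof}

\begin{example}\label{ex:alpha}
Let $G=\alpha_p$. Sending $f$ to the torsor $P_f\colon x^p=f$ defines a morphism $\AA^1\to\BG$. This is a $\mathbb G_a$-torsor for the action $a\cdot f=f+a^p$. By translation invariance, $df$ has order zero everywhere in the product metric.

For $j>0$ prime to $p$, the set $\{\ord f=-j\}$ is a family of balls with lattice $t^{-\lfloor j/p\rfloor}O_F$, and it has volume $(\LL-1)\LL^j$. The set $\{\ord f\ge0\}$ is a family of balls with lattice $O_F$, and it has volume $\LL$. Their images $\Delta_j$ and $\Delta_0$ partition $\Delta_G$. By Proposition \ref{prop:props}(3),
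\[
\mu_G(\Delta_0)=1,\qquad\mu_G(\Delta_j)=(\LL-1)\LL^{j-1-\lfloor j/p\rfloor}.
\]
These are the values proposed in \cite{TY}.

We have $v=0$ on $\Delta_0$. Let $\ord f=-j$ as above. The twist by $P_f$ of the indecomposable representation of dimension $e\le p$ is the span of $1,x,\dots,x^{e-1}$ in $K_F[x]/(x^p-f)$. These monomials have distinct orders modulo $\ZZ$. So the tuning module has the basis $t^{\lceil ij/p\rceil}x^i$, for $0\le i<e$. For a representation of dimension $d$ with Jordan blocks of sizes $d_\lambda$, Theorem \ref{thm:McKay} gives
\[
\Mst([\AA^d_k/\alpha_p])=\LL^d+(\LL-1)\sum_{j>0,\ p\nmid j}\LL^{\,j-1-\lfloor j/p\rfloor+d-v_j},\qquad v_j=\sum_\lambda\sum_{i=1}^{d_\lambda-1}\Bigl\lceil\frac{ij}{p}\Bigr\rceil .
\]
This is the series found in \cite{Y14} for the representation of $\ZZ/p$ with the same Jordan blocks. We thus recover the equality of the two stringy motives, which was first proved in \cite{PYR} by another method.
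\end{example}

\end{document}
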